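# Odd Khovanov homology as a Lagrangian Floer cohomology

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge 3$ we attach to a bridge diagram two Lagrangian products of $d$-spheres in an affine variety, and we prove that their integral Floer cohomology is a link invariant. When $d$ is odd and exceeds the homological width of the link, this invariant is odd Khovanov homology. We also show that the odd arc algebra is, up to signs, the Floer cohomology algebra of the Lagrangians given by crossingless matchings.

## 1. Introduction

Khovanov homology [Kh1] and the arc algebra $H^n$ [Kh2] were defined by combinatorial rules. A first link with geometry was the identification of the center of $H^n$ with the cohomology of a Springer variety [Kh3]. Seidel and Smith [SS1] then defined a link invariant as the Floer cohomology of two Lagrangian copies of $(S^2)^n$ in a nilpotent slice, and Manolescu [Ma] described it in terms of bridge diagrams. Abouzaid and Smith [AS1, AS2] proved that in characteristic zero this construction recovers $H^n$ and Khovanov homology.

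Ozsváth, Rasmussen and Szabó [ORS] found a second categorification of the Jones polynomial, odd Khovanov homology, built on exterior algebras. Naisse and Vaz [NV] constructed its arc algebra and identified the odd center with the odd Springer cohomology of Lauda and Russell [LR]. This algebra was later related to real Springer fibers [ENW], and the homology was extended to tangles [NP, SV].

Odd Khovanov homology is the second page of spectral sequences converging to Floer homologies of the branched double cover [Sc, Da, QY], and there is a physical proposal for a gauge-theoretic definition [MW]. To our knowledge, however, it has not itself been obtained as a Floer homology.

In this paper we obtain it as one. The Seidel–Smith variety is the member $d=2$ of a sequence of varieties containing Lagrangian copies of $(S^d)^n$. Even values of $d$ lead to Khovanov homology, and odd values lead to odd Khovanov homology.

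### 1.1. Overview of the construction and main results

Fix $d\ge3$ and put $q(v)=v_1^2+\dots+v_d^2$. Let $f\in\mathbb C[z]$ be monic of degree $2n$ with simple roots. We define
$$Y_f=\{(U,V,W)\;:\;UW+q(V)=f\},$$
where $U,W\in\mathbb C[z]$ are monic of degree $n$ and $V\in\mathbb C^d[z]$ has degree $<n$.

An *arc system* $\alpha$ is a set of $n$ disjoint smooth embedded arcs joining the roots of $f$ in pairs. Let $L_\alpha\subset Y_f$ be the set of triples such that $U$ has one root $z_k$ on each arc and
$$V(z_k)\in\sqrt{f(z_k)}\cdot S^{d-1},\qquad S^{d-1}\subset\mathbb R^d.$$
Then $L_\alpha\cong(S^d)^n$. A pair of arc systems $(\alpha,\beta)$ is a bridge diagram of a link $K$, and $L_\alpha,L_\beta$ are exact Lagrangians for a suitable Kähler form. We set
$$HF_d^*(K)=HF^*(L_\alpha,L_\beta;\mathbb Z),$$
a group graded up to an overall shift. The convention distinguishing $K$ from its mirror is fixed in Lemma 5.1.

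Write $Kh_d^{i,j}$ for integral odd Khovanov homology when $d$ is odd, and for integral Khovanov homology when $d$ is even. Its *width* is the least number of consecutive diagonals $i-j/2=\text{const}$ containing its support.

**Theorem 1.1.** *Let $d\ge3$.*

1. *The group $HF_d^*(K)$ is an invariant of the link $K$.*
2. *There is a spectral sequence with $E_2=Kh_d(K)$ converging to $HF_d^*(K)$. The group $Kh_d^{i,j}$ has total degree $i-dj/2$, and the only possible differentials have bidegrees $(1+kd,2k)$ with $k\ge1$.*
3. *If $d$ is larger than the width of $Kh_d(K)$, then, up to an overall shift,*
$$HF_d^m(K)\cong\bigoplus_{i-dj/2=m}Kh_d^{i,j}(K),$$
*and each sum has at most one nonzero term.*

The width depends only on $K$ and the parity of $d$. Hence, for every link, Floer cohomology in any large odd dimension computes odd Khovanov homology over $\mathbb Z$, including its relative bigrading. We do not prove that the spectral sequence degenerates for a fixed $d$ and all links.

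**Theorem 1.2.** *Let $d$ be odd. There is an isomorphism of groups $\bigoplus_{a,b}HF^*(L_a,L_b)\cong OH^n$, where $a,b$ run over the crossingless matchings of $2n$ points. Under it, the Floer product of homogeneous elements agrees up to sign with their product in any of the odd arc algebras $OH^n_C$ of* [NV].

Several ingredients come from earlier work. The variety $Y_f$ is a transverse Hilbert scheme in the sense of Atiyah and Hitchin [AH], and for $d=2$ the $L_\alpha$ are those of [Ma]. The use of a collision of three roots follows [SS1]. Khovanov and Seidel [KS] showed that the dimension of a Milnor fiber governs how a bigrading collapses in Floer cohomology. Colin, Honda and Tian [CHT] used higher-dimensional Milnor fibers to define link invariants by counting curves of higher genus.

Section 3 sets up the Lagrangians. In Section 4 we prove invariance and an exact triangle. Theorem 1.2 is proved in Section 5, and the rest of Theorem 1.1 in Section 6.

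## 2. Reminders

### 2.1. Odd Khovanov homology and the odd arc algebra

**Saddle maps.** For a collection $S$ of circles, let $\Lambda(S)$ be the graded commutative ring with one generator of degree $d$ and square zero for each circle. A merge identifies two generators $x_1,x_2$. A split acts by $\omega\mapsto(x_1+(-1)^dx_2)\,\omega$. For odd $d$ these are the maps of [ORS], and the split is defined up to sign.

The odd arc algebra is $OH^n=\bigoplus_{a,b}\Lambda(W(b)a)$ for odd $d$, where $W(b)$ is the reflection of $b$. Its products are composites of saddle maps, with signs depending on a choice $C$. It is associative up to sign [NV].

**The cube.** The resolutions of a link diagram and the saddle maps between them form a cube. The edge maps raise $i$ by $1$ and preserve $j$. Multiplication by a generator lowers $j$ by $2$, and $j$ has constant parity.

For even $d$, the composites around every face are nonzero. Any edge signs making the faces anticommute then give Khovanov homology.

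For odd $d$, the composites vanish exactly on the *ladybug* faces, where both paths split a circle and merge it back. There are two distinguished classes of edge signs, types $X$ and $Y$. Each is defined by prescribing the product of the four signs on every face. The two prescriptions are opposite on ladybugs, and elsewhere both express anticommutativity. Signs of both types exist, and all of them compute odd Khovanov homology [ORS, Lemma 1.2 and Theorem 1.3].

### 2.2. Bridge diagrams

Pushing an arc system into $\mathbb C\times[0,\infty)$ gives a trivial tangle, considered up to isotopy fixing its endpoints. A pair $(T,T')$ of such tangles presents the link obtained by gluing the reflection of $T$ to $T'$.

Let $\bar\alpha$ be a system of $n-1$ arcs, and let $\Delta$ be a disc meeting it only in a terminal segment of one arc. Replace the endpoint in $\Delta$ by three points and join two of them by an arc $\gamma\subset\Delta$. Then reroute the terminal segment in $\Delta\setminus\gamma$ to the third point. We call the result an *extension of $\bar\alpha$ by $\gamma$*. If $\bar\alpha$ represents $T$, all extensions by $\gamma$ represent the same tangle $T_\gamma$.

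**Theorem 2.1** (Hilden [Hi], Birman [Bi]).

1. *Arc systems representing the same tangle are related by isotopies and by exchanging two extensions of one system by the same arc.*
2. *Pairs of trivial tangles presenting the same link are related by simultaneous motions of the endpoints and by moves $(T,T')\leftrightarrow(T_\gamma,T'_{\gamma'})$, where $\gamma\cap\gamma'$ is a single common endpoint.*

In terms of braids, the stabilizer of the standard tangle is generated by $\sigma_1$, $\sigma_2\sigma_1^2\sigma_2$ and the $\sigma_{2i}\sigma_{2i-1}\sigma_{2i+1}\sigma_{2i}$. Only $\sigma_2\sigma_1^2\sigma_2$ changes the standard arc system. The move in (2) is the stabilization of plats.

### 2.3. Floer cohomology

We use the following standard facts, for which our reference is [Se].

**(F1)** In a Stein manifold with a holomorphic volume form, the closed exact graded spin Lagrangians form a $\mathbb Z$-graded $A_\infty$-category over $\mathbb Z$. Hamiltonian isotopic Lagrangians are isomorphic. The operations can be computed in any Liouville subdomain containing the Lagrangians.

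**(F2)** We have $HF^*(L,L)=H^*(L)$ as rings. If $x$ is a cohomology class of the ambient manifold and $y\in HF^*(L,L')$, then $x|_{L'}\cdot y=(-1)^{|x||y|}\,y\cdot x|_L$.

For a polynomial $g$ with simple roots, equip $A_g=\{(z,v):q(v)=g(z)\}$ with the Kähler potential $|z|^2+|v|^2$. An arc $\gamma$ joining two roots and avoiding the others gives a Lagrangian sphere
$$S_\gamma=\{(z,v): z\in\gamma,\ v\in\sqrt{g(z)}\,S^{d-1}\}.$$

**(F3)** Let $g$ be a cubic whose roots span a triangle. For one of the two cyclic orderings $\gamma_0,\gamma_1,\gamma_2$ of the sides, $S_{\gamma_2}$ is Hamiltonian isotopic to the Dehn twist of $S_{\gamma_1}$ along $S_{\gamma_0}$. Over any field there is then an exact triangle $S_{\gamma_0}\to S_{\gamma_1}\to S_{\gamma_2}\to S_{\gamma_0}[1]$, whose maps are nonzero multiples of the three intersection points [Se, Lemma 16.13 and Corollary 17.17].

All our Lagrangians are $2$-connected. They are therefore exact, have a unique spin structure, and have a grading that is unique up to shift. Isomorphisms between them are understood up to shift.

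## 3. The Lagrangians

### 3.1. The varieties

Let $\mathcal Y_n$ be the affine space of all triples $p=(U,V,W)$ of the degrees prescribed in Section 1.1. We regard $p$ as a polynomial with values in $\mathbb C^{d+2}$, and we write $Q(p)=\langle p,p\rangle=UW+q(V)$.

**Lemma 3.1.** *The variety $Y_f$ is smooth of dimension $nd$ and has a holomorphic volume form. The $L_\alpha$ all lie in one connected component, which is simply connected.*

*Proof.* A common zero of the components of $p$ would be a double root of $f$. So some linear combination $R$ of the components is coprime to $U$. Every polynomial of degree $<2n$ has the form $U\xi_1+R\xi_2$ with $\deg\xi_i<n$, hence $dQ_p$ is onto. Thus $Y_f$ is a smooth complete intersection, and it has a residue volume form.

Let $Y^\circ$ be the Zariski open set where $U$ has simple roots, distinct from those of $f$. The map $p\mapsto U$ makes $Y^\circ$ a fiber bundle over an open subset of $\mathbb C^n$. Its fiber is a product of smooth affine quadrics and is simply connected. The formula
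$$V=\Big(\tfrac{f+1}{2},\ \tfrac{\sqrt{-1}\,(f-1)}{2},\ 0,\dots,0\Big)\bmod U$$
gives a section of $Y_f$ over all of $\mathbb C^n$. So every loop in $Y^\circ$ is contractible in $Y_f$. The closure of $Y^\circ$ is the required component. ∎

If $U$ has simple roots $z_k$, then $p$ is determined by the points $(z_k,V(z_k))\in A_f$. Near $L_\alpha$ this identifies $Y_f$ with an open subset of $A_f^n$, and $L_\alpha$ with $\prod_kS_{\alpha_k}$.

### 3.2. Admissible submanifolds

We will let the Kähler form depend on the Lagrangian, in the spirit of [DS]. Let $\psi_0$ be the sum of the squared moduli of the coefficients of $p$. We abbreviate "plurisubharmonic" to "psh".

**Definition 3.2.** A *potential* on $Y_f$ is a smooth strictly psh function equal to $\psi_0$ outside a compact set. A closed $2$-connected submanifold is *admissible* if it is Lagrangian for $-dd^c\psi$ for some potential $\psi$.

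The Moser flow of the linear path from $\psi$ to $\psi_0$ has compact support. It carries an admissible $L$, through admissible submanifolds, to a Lagrangian for $\psi_0$. The potentials making $L$ Lagrangian form a convex set, so the result is well defined up to Hamiltonian isotopy. Thus $L$ determines an object of the Fukaya category of $(Y_f,\psi_0)$. If several submanifolds are Lagrangian for one potential, we may compute with that potential.

**Lemma 3.3.** *Admissibility is preserved by $C^\infty$-small deformations of $(f,L)$. Given finitely many smooth families of admissible submanifolds of $Y_{f_t}$, $t\in[0,1]$, the $A_\infty$-category that they span is independent of $t$.*

*Proof.* Suppose $L_0$ is Lagrangian for $\psi$, and extend $\psi$ to a smooth family of potentials on nearby fibers. Identify $L_t$ with $L_0$ and put $\theta_t=d^c\psi|_{L_t}$. For small $t$, the submanifold $L_t$ is totally real. By prescribing normal derivatives we can therefore find a small compactly supported function $\eta_t$ with $d^c\eta_t|_{L_t}=\theta_0-\theta_t$. Since $\theta_0$ is closed, $L_t$ is Lagrangian for the potential $\psi+\eta_t$.

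For the second claim we may now assume, locally in $t$, that all the submanifolds are Lagrangian for $\psi_0$. For a short time, symplectic parallel transport gives exact embeddings of a large Liouville subdomain of one fiber into the nearby fibers. In this subdomain the families become Hamiltonian isotopies, and (F1) applies. ∎

**Lemma 3.4.** *Let $X\subset\mathcal Y_n$ be compact and polynomially convex, and let $N$ be an open neighborhood of $X$. There is a compact neighborhood $N_0\subset N$ of $X$ with the following properties.*

1. *A holomorphic polygon with boundary in $N_0$ lies in $N_0$.*
2. *For every $f$ and every smooth strictly psh function $\varphi$ on $N\cap Y_f$, some potential equals $c\varphi+c'$ on $N_0\cap Y_f$, with $c>0$.*

*Proof.* By polynomial convexity there are polynomials $P_j$ and $\epsilon>0$ such that $\epsilon\psi_0+\log(1+\sum|P_j|^2)$ is less than $1$ on $X$ and greater than $2$ off $N$. Take its regularized maximum with $2\epsilon\psi_0-C$, for $C$ large. Compose the result with a convex nondecreasing function that vanishes exactly on $(-\infty,1]$ and is affine near $+\infty$.

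We obtain a psh function $\rho\ge0$ that is strictly psh where it is positive. Put $N_0=\rho^{-1}(0)$. The maximum principle gives (1). For (2), let $\chi$ be a cutoff function supported in $N$ and equal to $1$ near $N_0$. Then $\chi\varphi+C'\rho$ is strictly psh for large $C'$. After rescaling and adding a constant, it is a potential. ∎

**Lemma 3.5.** *Any finite collection of the $L_\alpha$ is Lagrangian for a common potential.*

*Proof.* The function $\varphi=\sum_k(|z_k|^2+|V(z_k)|^2)$, summed over the roots of $U$, is continuous and psh. It is smooth and strictly psh where $U$ has simple roots, and there it makes the $L_\alpha$ Lagrangian.

Let $\chi$ vanish near the given $L_\alpha$ and equal $1$ near the locus where $U$ has a multiple root. For small $\delta>0$, the function $\varphi+\delta\chi\psi_0$ is strictly psh on a large ball. Richberg's theorem [CE, Chapter 3] smooths it without changing it near the $L_\alpha$. Now apply Lemma 3.4 to a closed ball. ∎

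## 4. The collision of three roots

### 4.1. The local model

Let $n\ge2$, and let $\bar f=z\,k(z)$ be monic of degree $2n-2$ with simple roots. We identify $Y_{\bar f}$ with $Z=z\,Y_{\bar f}\subset\mathcal Y_n$. It lies in
$$\mathcal X=\{p\in\mathcal Y_n: Q(p)=gk\text{ for some monic cubic }g\},$$
over $g=z^3$.

For $\bar p\in Y_{\bar f}$, the vector $\nu=\bar p(0)$ is null and $\langle\nu,\partial_z\bar p(0)\rangle=k(0)/2\ne0$. So $\nu$ and $\partial_z\bar p(0)$ span a nondegenerate plane. Let $u$ be the null vector of this plane with $\langle u,\nu\rangle=1$, and let $E_{\bar p}$ be the orthogonal complement of the plane. Then $E\to Z$ is a holomorphic bundle of rank $d$ with a nondegenerate quadratic form, again denoted $q$.

Fix a large sublevel set $X\subset Z$ of the function $\psi_0(\bar p)$. It is polynomially convex in $\mathcal Y_n$.

**Lemma 4.1.** *Near $X$, the space $\mathcal X$ is isomorphic, compatibly with $g$, to a neighborhood of $\{(y,0,0,z^3):y\in X\}$ in*
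$$\{(y,\zeta,v,g)\;:\;y\in Z,\ \zeta\in\mathbb C,\ v\in E_y,\ q(v)=g(\zeta)\}.$$

*Proof.* As in Lemma 3.1, the image of $dQ$ at $z\bar p$ consists of the multiples of $z$ of degree $<2n$. Since $k(0)\neq0$, the space $\mathcal X$ is smooth of dimension $nd+3$ along $Z$. So is the model.

By the Docquier–Grauert theorem [Fo], there is a holomorphic retraction $r$ from a neighborhood of $Z$ onto $Z$. For $p$ near $X$, put $y=r(p)$. The polynomial $\langle u(y),p(z)\rangle$ has a unique zero $\zeta$ near $0$, and $p(\zeta)\in u^\perp=E_y\oplus\mathbb Cu$. Let $v$ be the $E_y$-component of $p(\zeta)/\sqrt{k(\zeta)}$. Then $q(v)=g(\zeta)$.

This map is the identity on $Z$, so it suffices to show that its derivative is injective there. Let $\xi$ be in the kernel at $z\bar p$. As $g$ is stationary, $\langle\bar p,\xi\rangle=0$, and in particular $\langle\nu,\xi(0)\rangle=0$. As $\zeta$ and $v$ are stationary, $\xi(0)$ is also orthogonal to $u$ and to $E$. Hence $\xi(0)=0$, so $\xi$ is tangent to $Z$. Finally $\xi=dr(\xi)=0$. ∎

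**Fibered Lagrangians.** Choose a smooth real form $E_{\mathbb R}\subset E$ on which $q$ is positive definite. The space of such choices is contractible. Since $u,\nu$ frame $E^\perp$, the bundle $E_{\mathbb R}$ is stably trivial, hence spin.

The real form defines a Hermitian metric on $E$. Its Chern connection $\nabla$ preserves $q$, because $q$ gives a holomorphic isometry $E\to E^*$. Therefore $\nabla$ preserves $E_{\mathbb R}$.

Apply Lemma 3.4 to a neighborhood $N$ of $X$ such that $N\cap\mathcal X$ is relatively compact in the chart. Let $\Delta$ be a small disc around $0$. Suppose that $g$ has simple roots in $\Delta$ and that $\gamma\subset\Delta$ joins two of them, avoiding the third. For an admissible $M\subset Y_{\bar f}$ in the interior of $X$, put
$$M_\gamma=\{(y,\zeta,v): y\in M,\ \zeta\in\gamma,\ v\in\sqrt{g(\zeta)}\,S(E_{\mathbb R,y})\}\subset Y_{gk},$$
where $S$ denotes the unit sphere. We take $\Delta$ so small that all these sets lie in the interior of $N_0$.

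**Lemma 4.2.** *The submanifold $M_\gamma$ is admissible. If several $M$ are Lagrangian for one potential $\psi$, then the corresponding $M_\gamma$ are Lagrangian for one potential.*

*Proof.* For large $C$, the function
$$\varphi=C\psi(y)+|\zeta|^2+|v|^2 \tag{1}$$
is strictly psh on $N\cap Y_{gk}$. Write $v=cw$ with $c=\sqrt{g(\zeta)}$ and $w\in S(E_{\mathbb R})$. The vector $\nabla w$ is real and orthogonal to $w$, so $d^c|v|^2$ restricts to $d^c|c|^2$ on $M_\gamma$. Thus $d^c\varphi|_{M_\gamma}$ is the sum of a closed form pulled back from $M$ and a form pulled back from $\gamma$. It is closed, and Lemma 3.4(2) applies. ∎

**Proposition 4.3.** *Suppose that $M$ is joined to $L_{\bar\alpha}$ by a family of admissible submanifolds. If $X$ is large enough and $\Delta$ is small enough, then $M_\gamma\cong L_\alpha$ for every extension $\alpha$ of $\bar\alpha$ by $\gamma$.*

*Proof.* By Lemma 3.3 we may take $M=L_{\bar\alpha}$, and we may move the roots and arcs inside $\Delta$. We can therefore assume that
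$$g=((z-s)^2-\epsilon)z,\qquad\gamma=[s-\sqrt\epsilon,s+\sqrt\epsilon],\qquad\alpha=\bar\alpha\cup\gamma.$$
Here $s\notin\bar\alpha$ is close to $0$, and $\epsilon>0$ is as small as we like. We will describe both Lagrangians as vanishing cycles for the function $\epsilon$ on
$$\mathcal X_s=\{p:Q(p)=((z-s)^2-\epsilon)\bar f\text{ for some }\epsilon\in\mathbb C\},$$
along $Z_s=(z-s)Y_{\bar f}$.

*Charts.* The set of monic $\bar U$ with one root on each arc of $\bar\alpha$ is polynomially convex. Indeed, any other polynomial is separated from it by a function $\sum_kh(z_k)$ of the roots, where $h$ is a Runge approximation to a suitable locally constant function. Intersecting the preimage of this set with a ball, we obtain a polynomially convex compact set $X_s\subset Z_s$. It contains $(z-s)M$, and $\bar U(s)\ne0$ on it. We may assume that $X_s$ lies in the domain of Lemma 4.1.

By a *chart* we mean an isomorphism, defined near $X_s$, from $\mathcal X_s$ to an open subset of a holomorphic orthogonal bundle $F$ over a neighborhood of $X_s$ in $Z_s$. We require that it identify $Z_s$ with the zero section and $\epsilon$ with the quadratic form.

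A chart and a positive real form $F_{\mathbb R}$ give a vanishing cycle, namely $\sqrt\epsilon\,S(F_{\mathbb R})$ over $(z-s)M$. It is admissible for small $\epsilon$, by the proof of Lemma 4.2. If $(\Psi_1,\Psi_2)$ is the transition map between two charts, then the maps
$$(y,w)\longmapsto\big(\Psi_1(y,tw),\ t^{-1}\Psi_2(y,tw)\big),\qquad 0\le t\le1,$$
preserve $\epsilon$ and connect it to a linear isometry. Any two positive real forms are also connected. So, for small $\epsilon$, any two such vanishing cycles are isomorphic.

*The first chart.* Write $U=(z-z_0)\bar U$ with $z_0$ near $s$, and put
$$v=\frac{V(z_0)}{\sqrt{\bar f(z_0)}},\qquad \bar V=\frac{V}{\sqrt{(z-s)^2-\epsilon}}\bmod\bar U.$$
The second square root is the branch close to $z-s$ near the roots of $\bar U$. Then $(\bar U,\bar V)$ determines a point of $Y_{\bar f}$, and $\epsilon=(z_0-s)^2-q(v)$. By the Chinese remainder theorem this is a chart. Its vanishing cycle is $L_\alpha$.

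*The second chart.* In the coordinates of Lemma 4.1 we have $Z_s=\{\zeta=s,\ v=0\}$ and $\epsilon=(\zeta-s)^2-q(v/\sqrt\zeta)$. This gives another chart, whose vanishing cycle is $M^s_\gamma$ with $M^s=r((z-s)M)$. As $s\to0$, the submanifolds $M^s$ tend smoothly to $M$. Hence $M^s_\gamma\cong M_\gamma$ by Lemmas 3.3 and 4.2. ∎

By Theorem 2.1(1), the isomorphism class of $L_\alpha$ depends only on the tangle $T$ represented by $\alpha$. We denote it by $L_T$.

### 4.2. Stabilization

**Proposition 4.4.** *If the segments $\gamma,\gamma'$ meet only in one common endpoint, then $HF^*(M_\gamma,M'_{\gamma'})\cong HF^*(M,M')$.*

*Proof.* We may assume that $M$ and $M'$ are transverse and Lagrangian for one potential. Let $\zeta_0$ be the common endpoint and put $\Sigma=\{\zeta=\zeta_0,\ v=0\}$. This is a copy of an open subset of $Z$, with normal bundle $E$. The Lagrangians $M_\gamma$ and $M'_{\gamma'}$ meet transversely in $M\cap M'\subset\Sigma$.

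*Strips.* Consider a Floer strip for the standard complex structure. It lies in $N_0$ by Lemma 3.4(1). Its coordinate $\zeta$ is bounded and holomorphic, with boundary values in the arc $\gamma\cup\gamma'$. So $\zeta$ is constant, equal to $\zeta_0$. Then $v$ vanishes on the boundary of the strip, hence everywhere. Thus the strip lies in $\Sigma$.

Choose a regular family $J_t$ for $(M,M')$ that is close to the standard structure and equal to it outside $X$. Lift it to $E\times\mathbb C$ using $\nabla$. The functions $q(v)$ and $\zeta$ remain holomorphic, so the lift preserves the hypersurface $Y_{gk}$. Use the lift near $N_0$, and cut it off to the standard structure further out.

If $J_t$ is close enough to the standard structure, the result is tame, and Gromov compactness keeps all strips in the region where it is the lift. The preceding argument then applies again. So the strips for $(M_\gamma,M'_{\gamma'})$ are exactly the strips for $(M,M')$, placed in $\Sigma$.

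*Regularity, degrees and signs.* The normal part of the linearized operator is $\bar\partial_\nabla$ on the pullback of $E$. Its boundary conditions are $e^{\sqrt{-1}\theta}E_{\mathbb R}$ and $e^{\sqrt{-1}\theta'}E_{\mathbb R}$, for constants with $\theta-\theta'\notin\pi\mathbb Z$.

If $\xi$ lies in its kernel, then $q(\xi)$ is a decaying holomorphic function with boundary values in two rays from $0$. Hence $q(\xi)=0$. On the boundary $|\xi|^2=|q(\xi)|$, so $\xi=0$.

This argument works for every connection preserving $q$ and $E_{\mathbb R}$, over every smooth strip. Trivialize $E_{\mathbb R}$ over the strip compatibly with its spin structure, and deform the connection to the trivial one. The normal operator is thereby deformed, through injective Fredholm operators, to an invertible translation-invariant operator. So it is invertible and contributes nothing to relative degrees.

It contributes no sign either. Indeed, by uniqueness, the spin structure of $M_\gamma$ along $M$ is the sum of those of $TM$ and $E_{\mathbb R}$, and the same holds for $M'$. The two Floer complexes are therefore isomorphic. ∎

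*Proof of Theorem 1.1(1).* By Lemma 3.3 and Propositions 4.3 and 4.4, the moves of Theorem 2.1(2) preserve $HF^*(L_T,L_{T'})$. ∎

In particular, (F2) shows that $HF_d^*$ of an unlink with $m$ components is free of rank $2^m$.

### 4.3. The exact triangle

**Proposition 4.5.** *Let $M$ represent a trivial tangle, let $\gamma_0,\gamma_1,\gamma_2$ be as in (F3), and put $L_j=M_{\gamma_j}$. The lowest nonzero group of $HF^*(L_0,L_1)$ is $\mathbb Z$, and $L_2$ is the cone of a generator.*

*Proof.* Choose $y_0\in M$. We may take $E_{\mathbb R}$ to be constant in a holomorphic orthogonal frame over a ball $B\subset Z$ around $y_0$. By (1), the model over $B$ is then an open subset of the Kähler product $B\times A_g$.

By Proposition 4.4, each $HF^*(L_i,L_j)$ with $i\ne j$ is a shift of $H^*(M)=H^*((S^d)^{n-1})$. The shifts can be read off in $B\times A_g$. By (F3) and Poincaré duality, we can choose gradings so that the lowest generators are
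$$t_0\in HF^0(L_0,L_1),\qquad t_1\in HF^0(L_1,L_2),\qquad t_2\in HF^1(L_2,L_0),$$
while the groups in the opposite directions start in degrees $d$, $d$ and $d-1$. Products of consecutive $t_j$ vanish for degree reasons.

*We claim that the Massey product $\mu^3(t_1,t_0,t_2)\in HF^0(L_2,L_2)=\mathbb Z$ is $\pm1$.*

Take a perfect Morse function on $M$ with minimum $y_0$ and Hessian the identity there. Let $M^0,\dots,M^3$ be graphs of small multiples of its differential, ordered so that $y_0$ has degree $0$ in $CF^*(M^i,M^j)$ for $i<j$. Let $\gamma_2'$ be a small push-off of $\gamma_2$ that meets it only at the endpoints, transversely. Consider
$$M^0_{\gamma_2},\qquad M^1_{\gamma_0},\qquad M^2_{\gamma_1},\qquad M^3_{\gamma'_2}.$$
Their Floer complexes have zero differential, since in each of them all degrees are congruent modulo $d$. So the Massey product counts quadrilaterals whose four corners lie over $y_0$.

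Without perturbations, such a quadrilateral, possibly broken, lies in $N_0$. Its projection to $Z$ has area zero by exactness, so the projection is constant. By Gromov compactness, all solutions for small perturbation data lie in the product region. There we choose data that are generic in the factor $A_g$ and trivial in the factor $B$. The solutions are then pairs consisting of the constant map $y_0$ and a quadrilateral in $A_g$.

For every conformal structure, the linearized operator of the constant map is a sum of rank one operators of index $0$, and is therefore invertible. The solutions are thus regular, and none is broken. Their count is unchanged by the further small perturbation needed to regularize all other moduli spaces.

Up to an overall sign, this count is the Massey product of the three intersection points in $A_g$. By (F3), that product is nonzero modulo every prime. This proves the claim.

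Let $C$ be the cone of $t_0$. The classes $t_2$ and $t_1$ define maps $L_2\to C\to L_2$, whose composite is $\pm1$ by the claim. Up to sign, the other composite is a nonzero idempotent of $C$.

Since $HF^{-1}(L_0,L_1)=HF^1(L_1,L_0)=0$, the degree zero endomorphisms of $C$ form the kernel of
$$HF^0(L_0,L_0)\oplus HF^0(L_1,L_1)\longrightarrow HF^0(L_0,L_1).$$
This kernel is $\mathbb Z\cdot\mathrm{id}$. So the idempotent is the identity and $C\cong L_2$. ∎

## 5. The Floer algebra of crossingless matchings

From now on $f$ has roots $1,\dots,2n$, and tangle diagrams are drawn in the lower half-plane. We call such a diagram *simple* if it is a disjoint union of embedded arcs and of pairs of arcs that cross once.

**Lemma 5.1.** *For one of the two orientations of $\mathbb C\times\mathbb R$, which we fix, the following holds. If $T_0$ and $T_1$ are the $0$- and $1$-resolutions of a crossing in a simple diagram $T$, then $L_T$ is the cone of a lowest generator of $HF^*(L_{T_0},L_{T_1})$.*

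*Proof.* Take disjoint disc neighborhoods of the connected pieces of $T$, and choose arc systems inside them. In the disc containing the crossing, regard the four endpoints as the corners of a square. The lower strand is a diagonal, and it bounds a triangle with two sides of the square. The tangles $T_0,T_1,T$ are the extensions of one arc system by the three sides of this triangle.

This picture is unique up to orientation-preserving diffeomorphism. Changing the orientation of $\mathbb C\times\mathbb R$ exchanges the names $T_0$ and $T_1$. So exactly one choice gives the cyclic order of (F3), and Proposition 4.5 applies. ∎

**Dots.** Let $\xi_i\in H^d(A_f)$ be dual to the Lefschetz thimble over the vertical ray going up from $i$. Orient the thimbles so that $\xi_i$ and $\xi_{i+1}$ agree on $S_{[i,i+1]}$. These spheres form a basis of $H_d(A_f)$, so $\sum_i(-1)^i\xi_i=0$.

An arc of a crossingless matching joins points $i,j$ of opposite parity. On the sphere over such an arc we therefore have $\xi_i=\xi_j=\pm1$, and the other classes vanish.

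Represent $\xi_i$ by a map to a topological abelian group $K(\mathbb Z,d)$. Summing it over the points $(z_k,V(z_k))$, with multiplicities, defines a class $x_i\in H^d(Y_f)$. For a crossingless matching $a$ we obtain
$$H^*(L_a)=\Lambda(W(a)a),$$
where $x_i$ restricts to the generator of the circle through $i$.

By (F2), the right actions of $x_i$ and $x_j$ on $HF^*(L_a,L_b)$ agree whenever $i$ and $j$ are joined in $a$ or in $b$. So $HF^*(L_a,L_b)$ is a right module over $\Lambda(W(b)a)$.

**Proposition 5.2.** *This module is free on one homogeneous generator $1_{ba}$. If $b$ and $c$ differ by a saddle, then left multiplication by $1_{cb}$ is, up to sign, the saddle map $\Lambda(W(b)a)\to\Lambda(W(c)a)$.*

*Proof.* Suppose that $b$ and $c$ differ by a saddle, and let $s$ be a lowest generator of $HF^*(L_b,L_c)$. By Lemma 5.1 its cone is $L_T$, for a diagram $T$ with one crossing. Let the circle counts of $W(b)a$ and $W(c)a$ be $m$ and $m+1$, in some order. Then $(a,T)$ presents an unlink with $m$ components.

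By Theorem 1.1(1), the three groups in the exact triangle for $HF^*(L_a,-)$ are free, of ranks $2^m$, $2^{m+1}$ and $2^m$. It follows that multiplication by $s$ has rank $2^m$ modulo every prime. So it is onto in the case of a merge, and injective with free cokernel in the case of a split.

Every matching can be reached from $a$ by saddles that each lower the number of circles formed with $a$ [Kh3]. Hence $HF^*(L_a,L_b)$ is a quotient of $H^*(L_a)$, and so is cyclic. It has the same rank as $\Lambda(W(b)a)$, so it is free. In particular $s=\pm1_{cb}$.

For a merge, multiplication by $s$ is a homogeneous surjection of modules, so it sends $1_{ba}$ to $\pm1_{ca}$.

For a split into circles with generators $x,x'$, the image is annihilated by $x-x'$. The annihilator of $x-x'$ is generated by $x+(-1)^dx'$ and has rank $2^m$. Since the cokernel is free, the image is the whole annihilator. Thus $1_{ba}$ is sent to $\pm1_{ca}(x+(-1)^dx')$. ∎

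*Proof of Theorem 1.2.* Proposition 5.2 gives the isomorphism of groups. In both algebras the dots commute with homogeneous elements up to sign. In both, $1_{cb}$ is, up to sign, the product of the saddle generators along a shortest path from $b$ to $c$. Finally, multiplication by a saddle generator is the same in both, up to sign. ∎

**Remark 5.3.** For odd $d$, the restrictions of the $x_i$ to $\bigoplus_aH^*(L_a)$ are the generators of the odd center found in [NV, Theorem 4.1]. Their supercentrality is an instance of (F2).

## 6. The cube of resolutions

The proof of Theorem 1.1(2) takes three steps. We express the Lagrangian of a simple diagram as a twisted complex, deduce a spectral sequence, and determine the signs on the ladybug faces.

### A twisted complex

The groups in Proposition 5.2 are free. We can therefore pass to a minimal model, over $\mathbb Z$, of the $A_\infty$-category of crossingless matchings.

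Let $T$ be a simple diagram. For a set $I$ of its crossings, let $b_I$ be the matching obtained by taking the $1$-resolution exactly at $I$, and write $L_I=L_{b_I}$. The diagram $W(b_J)b_I$ has $n-|I\triangle J|$ circles. By Proposition 5.2, the product of saddle generators along any shortest path from $I$ to $J$ in the cube is a lowest generator of $HF^*(L_I,L_J)$.

In particular, the two paths around a face have the same degree. So we can grade the $L_I$ in such a way that the generator $s_e$ of every increasing edge $e$ has degree $1$. A merge followed by the reverse split has degree $d$, so the generators of decreasing edges have degree $d-1$. Hence $HF^*(L_I,L_J)$ starts in degree
$$|J\setminus I|+(d-1)\,|I\setminus J|. \tag{2}$$

**Proposition 6.1.** *There are signs $\varepsilon(e)$ for which $\big(\bigoplus_IL_I,\ \sum_e\varepsilon(e)s_e\big)$ is a twisted complex. For any such signs, it is isomorphic to $L_T$.*

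*Proof.* Each face commutes up to a sign. These signs form a $2$-cocycle on the cube, because the product is associative and the triple composites are nonzero. The constant cochain $-1$ is also a cocycle, and the cube is contractible. So there are edge signs that make all faces anticommute.

A product $\mu^k$ of $k\ge3$ increasing edges has degree $2$, and so vanishes by (2). Thus the Maurer–Cartan equation holds.

For the second claim we use induction on the number of crossings. Choose a crossing. The two corresponding opposite faces are twisted complexes $C_0\cong L_{T_0}$ and $C_1\cong L_{T_1}$. The remaining edges form a cocycle $t\in\hom^1(C_0,C_1)$, and the whole complex is its cone.

By (2), $\hom(C_0,C_1)$ vanishes in degrees $\le0$. Since $t$ is a primitive cochain, it is a lowest generator of $HF^*(C_0,C_1)$. Lemma 5.1 concludes the proof. ∎

### The spectral sequence

Let $D$ be a connected link diagram. Choose an embedded path passing through all its crossings and transverse to its strands. A thin disc around the path meets $D$ in a simple diagram $T$. The complementary disc in $S^2$ meets $D$ in a crossingless matching $a$.

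Apply $\hom(L_a,-)$ to the twisted complex for $L_T$, and filter by $|I|$. This gives a spectral sequence converging to $HF^*(L_a,L_T)$. By Proposition 5.2, its first page is the cube of resolutions of $D$, with some edge signs $\varepsilon$ that make all faces anticommute. The edge maps have degree $1$ and the dots have degree $d$. So the total degree is $i-dj/2$, up to a constant.

By Proposition 6.1, each subcube gives in the same way a spectral sequence for the corresponding partial resolution of $D$.

For even $d$, the second page is Khovanov homology by Section 2.1. For odd $d$, anticommutativity imposes no condition on the ladybugs, so we must still show that $\varepsilon$ has type $X$ or $Y$.

### The ladybug signs

The full twist stabilizes the standard tangle, so every link is the plat closure of a positive braid. For suitable $m\ge2$ and $l\ge1$, this closure is a partial resolution of the plat closure $D$ of
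$$(\sigma_2\sigma_4\cdots\sigma_{2m-2}\,\sigma_1\sigma_3\cdots\sigma_{2m-1})^l\ \sigma_2\sigma_4\cdots\sigma_{2m-2}.$$
It therefore suffices to treat this $D$.

**Lemma 6.2.** *Let $d$ be odd. Any edge signs $\varepsilon$ that make the cube of $D$ anticommute have type $X$ or type $Y$.*

*Proof.* Choose signs $\varepsilon_0$ of type $X$, and let $\delta$ be the coboundary of $\varepsilon/\varepsilon_0$. Then $\delta$ is a $2$-cocycle that equals $1$ on all faces other than ladybugs. We must show that it is constant on the ladybugs.

Take the checkerboard coloring in which the regions inside the cups are shaded. The Tait graph of $D$ is a rectangular grid. Resolutions correspond to spanning subgraphs $G$, and the number of circles is $b_0(G)+b_1(G)$. Passing from the $0$- to the $1$-resolution adds a horizontal edge or deletes a vertical edge.

Counting circles shows that the ladybugs are the following triples $(e,h,G)$. Here $e$ is a vertical edge, $h$ is a horizontal edge, and $G$ is a subgraph containing neither. The ends of $e$ are connected in $G\cup h$ but not in $G$. This last condition is symmetric in $e$ and $h$.

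We claim that $\delta$ has the same value on two ladybugs in each of these cases:

* **(H)** they have the same $e$ and the same vertical edges in $G$;
* **(V)** they have the same $h$ and the same horizontal edges in $G$.

For (H), fix $e$ and the vertical edges of $G$. A face with two horizontal directions is never a ladybug. So the values of $\delta$ on faces with directions $e$ and a horizontal edge form a $1$-cocycle on the cube of horizontal edge sets. This cocycle is the coboundary of a function $\phi$.

The horizontal edge sets for which the ends of $e$ are connected form an upper set in this cube, and the others form a lower set. Each of the two sets is connected, and the cocycle is trivial within each. So $\phi$ is constant on each set. The ladybugs are exactly the edges between the two sets, which proves (H). The proof of (V) is symmetric.

Now take any ladybug $(e,h,G)$. There is a cycle through $e$ in $G\cup e\cup h$, so $G$ contains another vertical edge $e'$ in the row of $e$. We make three changes, each of which produces a ladybug.

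1. By (H), replace the horizontal edges by the top and bottom sides of the rectangle between $e$ and $e'$, taking for $h$ the top edge adjacent to $e$.
2. By (V), replace the vertical edges of $G$ by the single edge in the row of $e$ at the other end of $h$.
3. By (H), delete the superfluous horizontal edges.

After these changes, $G\cup e\cup h$ is the boundary of a unit square. The four ladybugs supported on one unit square are related by (H) and (V).

Suppose that two unit squares share a vertical edge $e$, and start from a ladybug $(e,h,G)$ on the first square. Add the far vertical edge of the second square by (V). Move the horizontal edges to the second square by (H). Then delete the far vertical edge of the first square by (V). We reach a ladybug on the second square. Squares sharing a horizontal edge are treated symmetrically.

So $\delta$ is constant on the ladybugs. ∎

*Proof of Theorem 1.1(2) and (3).* By part (1), we may present $K$ as a partial resolution of the grid diagram $D$. The spectral sequence of the corresponding subcube has $E_2=Kh_d(K)$; for odd $d$ this is Lemma 6.2.

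A higher differential raises $i$ by at least $2$, changes $j$ by an even integer $2k$, and raises $i-dj/2$ by $1$. So its bidegree is $(1+kd,2k)$ with $k\ge1$. This proves (2).

Such a differential raises $i-j/2$ by at least $d$. Moreover, two distinct bidegrees of equal total degree differ by $(kd,2k)$ with $k\neq0$, so their values of $i-j/2$ differ by at least $d-1$. If the width is less than $d$, then $i-j/2$ varies by at most $d-2$ on the support. Hence there are no differentials and no extension problems. This proves (3). ∎

**Example 6.3.** Both homologies of the trefoil have width $2$. Comparing with their known values, we find that $HF_d^*$ of the trefoil is, for every $d\ge3$, a sum of shifted copies of $H^*(S^d)$ and of the cohomology of the unit tangent bundle of $S^d$. The latter contains a $\mathbb Z/2$ exactly when $d$ is even. This is the torsion that Khovanov homology has and odd Khovanov homology lacks.

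## 7. Perspectives

The main question we leave open is whether the spectral sequence degenerates for all links and all $d\ge3$. A positive answer for $d=3$ would realize odd Khovanov homology by Lagrangians $(S^3)^n$. In characteristic zero, one could try to adapt the formality argument of [AS1].

The group $O(d)$ acts on $Y_f$ and preserves every $L_\alpha$. The fixed locus of a reflection is the variety for $d-1$, and that of a coordinate $SO(2)$ is the variety for $d-2$. For $d=1$ one finds the fixed locus that Seidel and Smith [SS2] relate to the Heegaard Floer homology of the branched double cover. From even $d$ it is reached using a reflection, whereas from odd $d$ it is the fixed locus of a circle action. This suggests a geometric reason why the spectral sequence to the branched double cover lifts to the integers for the odd theory [QY]. We have not established the localization theorem that this would require.

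## References

[AH] M. Atiyah, N. Hitchin, *The geometry and dynamics of magnetic monopoles*, Princeton University Press, 1988.

[AS1] M. Abouzaid, I. Smith, The symplectic arc algebra is formal, *Duke Math. J.* 165 (2016).

[AS2] M. Abouzaid, I. Smith, Khovanov homology from Floer cohomology, *J. Amer. Math. Soc.* 32 (2019).

[Bi] J. Birman, On the stable equivalence of plat representations of knots and links, *Canad. J. Math.* 28 (1976).

[CE] K. Cieliebak, Y. Eliashberg, *From Stein to Weinstein and back*, American Mathematical Society, 2012.

[CHT] V. Colin, K. Honda, Y. Tian, Applications of higher-dimensional Heegaard Floer homology to contact topology, *J. Topol.* 17 (2024).

[Da] A. Daemi, Abelian gauge theory, knots and odd Khovanov homology, preprint, 2015.

[DS] J. Duval, N. Sibony, Polynomial convexity, rational convexity, and currents, *Duke Math. J.* 79 (1995).

[ENW] J. N. Eberhardt, G. Naisse, A. Wilbert, Real Springer fibers and odd arc algebras, arXiv:2003.07297.

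[Fo] F. Forstnerič, *Stein manifolds and holomorphic mappings*, Springer, 2011.

[Hi] H. Hilden, Generators for two groups related to the braid group, *Pacific J. Math.* 59 (1975).

[Kh1] M. Khovanov, A categorification of the Jones polynomial, *Duke Math. J.* 101 (2000).

[Kh2] M. Khovanov, A functor-valued invariant of tangles, *Algebr. Geom. Topol.* 2 (2002).

[Kh3] M. Khovanov, Crossingless matchings and the cohomology of $(n,n)$ Springer varieties, *Commun. Contemp. Math.* 6 (2004).

[KS] M. Khovanov, P. Seidel, Quivers, Floer cohomology, and braid group actions, *J. Amer. Math. Soc.* 15 (2002).

[LR] A. Lauda, H. Russell, Oddification of the cohomology of type A Springer varieties, arXiv:1203.0797.

[Ma] C. Manolescu, Nilpotent slices, Hilbert schemes, and the Jones polynomial, *Duke Math. J.* 132 (2006).

[MW] V. Mikhaylov, E. Witten, Branes and supergroups, arXiv:1410.1175.

[NP] G. Naisse, K. Putyra, Odd Khovanov homology for tangles, arXiv:2003.14290.

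[NV] G. Naisse, P. Vaz, Odd Khovanov's arc algebra, arXiv:1604.05246.

[ORS] P. Ozsváth, J. Rasmussen, Z. Szabó, Odd Khovanov homology, *Algebr. Geom. Topol.* 13 (2013).

[QY] H. Qiu, F. Ye, Monopole triangle over integers, arXiv:2606.29882.

[Sc] C. Scaduto, Instantons and odd Khovanov homology, *J. Topol.* 8 (2015).

[Se] P. Seidel, *Fukaya categories and Picard–Lefschetz theory*, European Mathematical Society, 2008.

[SS1] P. Seidel, I. Smith, A link invariant from the symplectic geometry of nilpotent slices, *Duke Math. J.* 134 (2006).

[SS2] P. Seidel, I. Smith, Localization for involutions in Floer cohomology, *Geom. Funct. Anal.* 20 (2010).

[SV] L. Schelstraete, P. Vaz, Odd Khovanov homology and higher representation theory, arXiv:2311.14394.
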